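\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\def\Cb{{\mathbb C}}\def\Db{{\mathbb D}}\def\Fb{{\mathbb F}}
\def\Pb{{\mathbb P}}\def\Qb{{\mathbb Q}}\def\Zb{{\mathbb Z}}
\def\Ac{{\mathcal A}}\def\Fc{{\mathcal F}}\def\Gc{{\mathcal G}}
\def\Kc{{\mathcal K}}\def\Oc{{\mathcal O}}\def\Pc{{\mathcal P}}
\def\Xc{{\mathcal X}}\def\Xf{{\mathfrak X}}\def\tf{{\mathfrak t}}
\def\mf{{\mathfrak m}}
\def\sEnd{{\mathcal E}nd}\def\sHom{{\mathcal H}om}\def\sExt{{\mathcal E}xt}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Def}{Def}
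\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\fil}{fil}\DeclareMathOperator{\rsw}{rsw}
\begin{document}

\title[Holomorphic T-duality across singular fibers]{Holomorphic T-duality across the singular fibers of a Lagrangian fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Holomorphic T-duality exchanges the twisting of a family of complex tori with a gerbe on the dual family, and identifies the two derived categories. We prove that it extends across the singular fibers of a principally polarized Lagrangian fibration with section on a compact hyperk\"ahler manifold of any dimension, provided the fibers are integral or become integral after a small deformation. For the deformation types $K3^{[n]}$ and OG10 this leaves no condition on the singular fibers. The proof makes no use of curves or Jacobians. It rests on a sharp Bogomolov inequality for certain noncommutative algebras on a hyperk\"ahler manifold, in which equality forces the algebra to be Azumaya. Modulo a prime $p$, these algebras degenerate to the sheaf of $p$-th roots of functions.
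\end{abstract}
\tableofcontents

\section{Introduction}
Two holomorphic families of complex tori, each carrying an $\Oc^*$-gerbe, are called T-dual if their fibers are dual tori and the fiberwise Fourier--Mukai transform identifies their derived categories of twisted sheaves. This is the complex counterpart of topological T-duality, where one compares twisted $K$-theory.

The torus fibrations of interest in mirror symmetry \cite{SYZ} have singular fibers. Daenzer's groupoid construction of T-duals \cite{D} needs a global group action, and his paper leaves two problems open that concern us here: to treat singular fibers which destroy that action, and to bring in complex structures. The two problems meet on a compact hyperk\"ahler manifold, where the fibration is a holomorphic Lagrangian fibration $\pi:X\to B=\Pb^n$. The question is whether the Poincar\'e bundle of the smooth fibers extends to the kernel of a derived equivalence. Versions of it appear in \cite{DP}, \cite{Sa}, \cite{AF} and \cite[\S3.3]{T}, and such a kernel is the starting point of the theory in \cite{MSY}.

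Several methods are available. Smooth families are covered by Mukai's theorem \cite{Mu} and its extensions to gerbes \cite{DP,BB}; for single tori there are further gerby and noncommutative versions \cite{BD,AB}. Elliptic surfaces and threefolds are treated in \cite{BM,DP}. In higher dimension the main result is Arinkin's autoduality for compactified Jacobians of integral curves with planar singularities \cite{Ar}, which uses Haiman's work on Hilbert schemes. It was applied to $K3$ surfaces in \cite{ADM} and extended to reduced curves in \cite{MRV}; see also \cite{Yu} for Prym varieties. These results describe the fibers by means of curves. For a general Lagrangian fibration with integral fibers, Arinkin and Fedorov \cite{AF} obtain a fully faithful functor defined on an open part of the dual, but not an equivalence.

This paper gives a method which needs no description of the fibers. Its results are as follows.
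\begin{itemize}
\item Let $\pi:X\to B$ be a principally polarized Lagrangian fibration with a section. Suppose that $\pi$, or a sequence of deformations converging to $\pi$, has integral fibers. Then the Poincar\'e bundle extends to a sheaf on $X\times_BX$, flat over both factors, which is the kernel of an autoequivalence of $D^b(X)$ (Theorem \ref{T:main}). The deformation type of $X$ is arbitrary.
\item The fibration has Tate--Shafarevich twists $X^s$, and these carry gerbes $\alpha_u$, where $s,u\in\Cb$. For all $s$ and $u$ the same kernel gives an equivalence
\[ D^b(X^s,\alpha_{-u})\simeq D^b(X^u,\alpha_s). \]
This is the duality proposed by Donagi and Pantev for genus one fibrations.
\item These statements apply to every Lagrangian fibration with a section on a manifold of type OG10, and to every principally polarized one on a manifold of type $K3^{[n]}$ (Corollary \ref{C:known}). The fibers may be reducible and nonreduced.
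\item On any projective hyperk\"ahler manifold of dimension $2n$, for all large primes $p$, there are $p$-torsion Brauer classes which we call wild. Let $\Ac$ be a reflexive algebra of rank $p^{2n}$ in such a class, Azumaya in codimension one. Then for $h$ ample,
\[ \int_Xc_2(\Ac)\,h^{2n-2}\ \ge\ \frac{p^{2n-2}(p^2-1)}{12}\int_Xc_2(X)\,h^{2n-2}, \]
and equality implies that $\Ac$ is Azumaya (Theorem \ref{T:frobenius}).
\end{itemize}

Here is an outline of the proof of the duality.
\begin{enumerate}
\item Extend the Poincar\'e bundle to a reflexive sheaf $\Pc$. If $\Pc$ is flat, a dimension count shows that it gives an equivalence (Section \ref{S:flat}).
\item Flatness follows once the transforms $E$ of infinitely many ample line bundles are locally free. We use line bundles whose fiber degree is a prime $p$, so that $E$ has rank $p^n$, and we compute two Chern numbers of $\sEnd E$ (Section \ref{S:transforms}).
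\item Twisting the fibration on one side changes the gerbe on the other, without changing $E$ locally. We use this freedom to make the Brauer class of $\sEnd E$ wild (Section \ref{S:wild}).
\item Then $\sEnd E$ becomes commutative modulo $p$ and embeds in $\Oc^{1/p}$. The Chern numbers force the embedding to be an isomorphism. Since $\Oc^{1/p}$ is locally free, so is $E$ (Sections \ref{S:frobenius} and \ref{S:duality}).
\end{enumerate}

The idea of producing vector bundles on a symplectic variety from noncommutative deformations of $\Oc^{1/p}$ is due to Bezrukavnikov and Kaledin \cite{BK}. We use it in the opposite direction and in mixed characteristic, by way of Kato's refined Swan conductor \cite{K,BN}. The dimension count in Step (1) follows \cite{Ar,AF,BM}. The constant in the inequality above is the discriminant of O'Grady's rigid bundles on manifolds of type $K3^{[n]}$ \cite{OG}, and our use of the Riemann--Roch polynomial follows \cite{DHMV}.

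\section{Lagrangian fibrations and their translations}
A \textbf{hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold $X$, of dimension $2n$, for which $H^0(X,\Omega^2)$ is spanned by a symplectic form $\omega$. A \textbf{Lagrangian fibration} is a holomorphic surjection $\pi:X\to B=\Pb^n$ with connected Lagrangian fibers. We write $f$ for the pullback of the hyperplane class and $q$ for the Beauville--Bogomolov form, so that $q(f)=0$. We use the analytic topology except in Sections \ref{S:wild} and \ref{S:frobenius}. The following facts will be needed.

\begin{prop}\label{P:facts} Let $\pi:X\to B$ be a Lagrangian fibration with $X$ projective.
\begin{enumerate}
\item \cite{Ma1,Ma2} The map $\pi$ is flat, its smooth fibers are abelian varieties, and $R^i\pi_*\Oc_X\simeq\Omega^i_B$. For $i=1$ the isomorphism sends a $1$-form $v$ to the contraction of an ample class with the vector field $\omega$-dual to $\pi^*v$.
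\item \cite{Og} Restriction of $H^2(X,\Qb)$ to a smooth fiber has rank one and kernel $f^\perp$.
\item \cite{H} There is a polynomial $R$ of degree $n$ with $\int_Xe^\lambda\td(X)=R(q(\lambda))$ for all $\lambda\in H^2(X,\Qb)$.
\end{enumerate}
\end{prop}

If $\pi$ has a section then $X$ is automatically projective. Indeed, the class $q$-dual to a line in the section is a rational $(1,1)$-class not orthogonal to $f$, so the projectivity criterion of \cite{H} applies.

\begin{defn} The fibration is \textbf{principally polarized} if some $\theta\in H^2(X,\Zb)$ restricts to a principal polarization $\Theta$ on the smooth fibers. We do not require $\theta$ to be a $(1,1)$-class. A class or line bundle has \textbf{degree} $k$ if it restricts to $k\Theta$. Thus $\deg\lambda=q(\lambda,f)/q(\theta,f)$.
\end{defn}

\begin{defn} A \textbf{good family} is a smooth family $\Xc\to\Db$ of hyperk\"ahler manifolds $X_z$ over a disc, with a map $\pi:\Xc\to S:=B\times\Db$ over $\Db$ and a section $\sigma:S\to\Xc$. Each $X_z\to B$ is required to be a principally polarized Lagrangian fibration, with integral fibers when $z\neq0$.
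\end{defn}
A single fibration with integral fibers will be regarded as a constant good family. We fix a good family, shrink $\Db$ when necessary, and write $X_b$ for the fiber over $b\in S$.

By Proposition \ref{P:facts}(1) and semicontinuity, the sheaves $R^i\pi_*\Oc_\Xc$ are locally free and commute with base change, and $R^2\pi_*\Oc_\Xc$ has no nonzero global sections. Put $\tf:=R^1\pi_*\Oc_\Xc$. The Leray spectral sequence gives
\begin{equation}\label{E:leray}
H^2(\Xc,\Oc)\simeq H^1(S,\tf).
\end{equation}
Hence every class in $H^2(\Xc,\Zb)$ is, locally over $S$, the Chern class of a line bundle. Let $L$ denote such a local line bundle for $\theta$, and $H$ one for a sufficiently ample class $h$ on $X_0$. We may assume that $H$ is relatively very ample, so $\pi$ is locally projective.

A local section $v$ of $\tf$ determines two things. By the exponential sequence it gives a line bundle $\xi_v$, which we trivialize along $\sigma$. By the isomorphism $\tf\simeq\Omega^1_{S/\Db}$ it gives a vertical vector field. These fields commute, and we call the time one flow the \textbf{translation} $T_v$. We use $c_1(L)$ to define the isomorphism, scaled so that $T_v^*L\simeq L\otimes\xi_v$ on smooth fibers. Isomorphisms between local objects are always meant locally over $S$. Those below also hold when $v$ depends on holomorphic parameters.

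\begin{lem}\label{L:translations}\
\begin{enumerate}
\item If $M$ is a local line bundle of degree $k$, then $T_v^*M\simeq M\otimes\xi_{kv}$.
\item If $v$ is a section of $R^1\pi_*\Zb$, then $T_v$ is the identity. If $\xi_v|_{X_b}$ is trivial, then $T_v$ is the identity on $X_b$.
\item Let $B_0$ be an irreducible locally closed analytic subset of codimension $c$ in $B\times\{z\}$. For almost all $b\in B_0$, the $v\in\tf_b$ whose vector field has a zero on $X_b$ lie in a subspace of dimension $c$.
\item Let $\gamma\in H^2(X_z,\Zb)$. Suppose that $\gamma$ is orthogonal to $\Pic X_z$, or that $\gamma$ has degree $0$ and $X_z$ has integral fibers. Then $\gamma$ is torsion on every fiber of $X_z$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The bundles $T_{tv}^*M\otimes M^{-1}$, $t\in\Cb$, form a topologically trivial family. So they equal $\xi_{w(t)}$ with $w$ holomorphic and $w(0)=0$. We have $w(t)=ktv$ on smooth fibers, hence everywhere.

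(2) The first claim holds on smooth fibers because $\Theta$ is principal, hence everywhere. If $\xi_v|_{X_b}$ is trivial, then $v(b)$ is the value of a local section of $R^1\pi_*\Zb$.

(3) Stratify $\pi^{-1}(B_0)$ by manifolds. By Sard's theorem, for almost all $b$ the image of $d\pi$ contains $T_bB_0$ at every point of $X_b$. If the field of $v$ vanishes at such a point, then so does $\pi^*v$, and $v$ is conormal to $B_0$.

(4) Locally over $B$ the class $\gamma$ comes from a line bundle. This bundle is numerically trivial on each fiber: in the first case because $\gamma$ vanishes on every curve, and in the second by the Hodge index theorem on the integral fiber. A numerically trivial line bundle has a power in $\Pic^0$. For the last two facts see \cite[Theorem 9.6.3]{Kl}.
\end{proof}

We call an integral class \textbf{locally trivial} if it vanishes on every fiber. Since $R^2\pi_*\Zb$ is constructible, part (4) shows that the lattice $(\Pic X_z)^\perp$ has a sublattice of finite index whose classes are locally trivial on $X_z$. For $z=0$ we shrink $\Db$ so that they are locally trivial on all of $\Xc$.

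\section{The Poincar\'e sheaf, twisted fibrations and gerbes}
Let $\Xc^\circ$ be the set of smooth points of the integral fibers. The map $v\mapsto T_v\sigma$ from the total space of $\tf$ to $\Xc$ is \'etale. Its image contains $\Xc^\circ$, because the orbit of a smooth point is open in its fiber. If $T_v$ fixes $\sigma(b)$, then $v$ extends to a local section whose translation fixes $\sigma$, and that translation is the identity. So $\Xc^\circ$ is a family of commutative groups with an action $a:\Xc\times_S\Xc^\circ\to\Xc$.

On $\Xc\times_S\Xc^\circ$ consider the line bundle
\[ a^*L\otimes\pr_1^*L^{-1}\otimes\pr_2^*L^{-1}\otimes\pi^*\sigma^*L. \]
It is trivialized along $\sigma\times\Xc^\circ$, and its restriction to $\Xc\times T_v\sigma$ is $\xi_v$. It is therefore independent of $L$, and the local definitions glue.

The complement of $\Xc^\circ\times_S\Xc^\circ$ in the local complete intersection $\Xc\times_S\Xc$ has codimension at least two, so the latter space is normal. Since $\pi$ is locally projective, $a$ is a meromorphic map on it. Hence our line bundle has a unique reflexive coherent extension.

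\begin{defn} This extension is the \textbf{Poincar\'e sheaf} $\Pc$.
\end{defn}
On $\Xc^\circ\times_S\Xc^\circ$ the defining formula is symmetric, so $\Pc$ is symmetric in the two factors. From $\xi_{v+w}=\xi_v\otimes\xi_w$ and reflexivity we obtain
\begin{equation}\label{E:biext}
(1\times T_v)^*\Pc\simeq\Pc\otimes\pr_1^*\xi_v,\qquad (T_v\times1)^*\Pc\simeq\Pc\otimes\pr_2^*\xi_v.
\end{equation}

Let $s=(s_{ij})$ and $u=(u_{ij})$ be $\tf$-valued $1$-cocycles on a good cover $\{U_i\}$ of $S$. Regluing the $\pi^{-1}U_i$ by the translations $T_{s_{ij}}$ gives the \textbf{twisted fibration} $\Xc^s$. Replacing $s$ by $ts$, $t\in\Cb$, exhibits it as a deformation of $\Xc$. Translations act trivially on $R^i\pi_*\Oc$, so \eqref{E:leray} holds for $\Xc^s$ as well. Thus $u$ exponentiates to an $\Oc^*$-\textbf{gerbe} $\alpha_u$ on $\Xc^s$. An $\alpha_u$-twisted sheaf consists of sheaves $F_i$ over the $U_i$ and isomorphisms $F_i\simeq F_j\otimes\xi_{u_{ij}}$ compatible with the multiplication of the gerbe. For a single fibration $X$, the parameters $s$ and $u$ run over $H^1(B,\Omega^1_B)=\Cb$. We write $D^b(X^s,\alpha_u)$ for the derived category of twisted sheaves with bounded coherent cohomology.

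\begin{lem} The copies of $\Pc$ over the $U_i$ glue to an $\alpha_u\boxtimes\alpha_s$-twisted sheaf $\Pc^{s,u}$ on $\Xc^s\times_S\Xc^u$.
\end{lem}
\begin{proof} Equation \eqref{E:biext} provides the gluing isomorphisms. Every automorphism of $\Pc$ is a unit on the base, so their failure to be compatible is a class in $H^2(S,\Oc^*)$. This group is zero.
\end{proof}
After restricting to $X=X_z$, this kernel defines the \textbf{T-duality transform}
\[ \Phi^{s,u}:D^b(X^s,\alpha_{-u})\longrightarrow D^b(X^u,\alpha_s). \]

\section{Flatness implies duality}\label{S:flat}
In this section we reduce the duality to the flatness of $\Pc$.

\begin{lem}\label{L:homogeneous} Let $b$ and $c$ be as in Lemma \ref{L:translations}(3). Let $\Gc$ be a coherent sheaf on $X_b$ with $T_v^*\Gc\simeq\Gc$ for all $v\in\tf_b$. Then the $v$ for which $H^*(X_b,\Gc\otimes\xi_v)\neq0$ lie in countably many affine subspaces of dimension $c$.
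\end{lem}
\begin{proof}
Let $G\subset\Aut^0(X_b)$ be the Zariski closure of the translations. It is connected and commutative, so a closed orbit $O$ is an abelian variety. The pairs consisting of $g\in G$ and an isomorphism $g^*\Gc\simeq\Gc$ form an algebraic group. Its identity component $\tilde G$ maps onto $G$.

By Lemma \ref{L:translations}(1) the bundle $\xi_v$ is also invariant. It therefore defines a central extension of $\tilde G$ by $\Cb^*$, which acts on $H^i(\Gc\otimes\xi_v)$ with $\Cb^*$ acting by scalars. If this space is nonzero, its determinant is a character of nonzero weight. The extension, viewed as a $\Cb^*$-bundle, is then torsion in $\Pic\tilde G$. That bundle is the pullback of $\xi_v|_O$ under an orbit map.

The kernel of $\Pic O\to\Pic\tilde G$ is countable, since it is induced by characters of the stabilizer. So $\xi_v|_O$ lies in a countable subset of $\Pic^0O$. Finally, $\xi_{dv}=T_v^*H\otimes H^{-1}$ with $d=\deg H$, and $H|_O$ is ample. Hence the differential of $v\mapsto\xi_v|_O$ kills only fields which vanish on $O$.
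\end{proof}

\begin{prop}\label{P:flat} Suppose that, above an open set $U\subset S$, the sheaf $\Pc$ is flat over the second factor. Then for all $z$, $s$ and $u$, the transform $\Phi^{s,u}$ is an equivalence over every open subset of $U\cap(B\times\{z\})$.
\end{prop}
\begin{proof}
Work over $U$, view $\Pc$ as a sheaf on $\Xc\times_\Db\Xc$, and put
\[ \Kc:=R\pr_{23*}R\sHom(\pr_{12}^*\Pc,\pr_{13}^*\Pc). \]
This is the convolution of $\Pc$ with its derived dual. It suffices to show that $\Kc$ is a shifted line bundle on the diagonal. That property is local over $S$, so it passes to the twisted kernels. It is preserved by restriction to $X_z$, and by the symmetry of $\Pc$ it also holds for the convolution in the other order.

For $y\in X_b$ let $\Fc_y$ be the restriction of $\Pc$ to $X_b\times\{y\}$. By flatness, the derived fiber of $\Kc$ at $(y,y')$ is $R\Hom_{X_z}(\Fc_y,\Fc_{y'})$. So $\Kc$ is locally a complex of vector bundles in degrees $0,\dots,2n$.

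Let $W$ be a component of the support of $\Kc$ in $X_z\times X_z$. It lies in $X_z\times_BX_z$. Let $c$ be the codimension of its image in $B$, and take a general $b$ in that image. By \eqref{E:biext},
\[ T_v^*\Fc_y\simeq\Fc_y,\qquad \Fc_{T_vy}\simeq\Fc_y\otimes\xi_v. \]
If $i$ is the inclusion of $X_b$ in $X_z$, the cohomology sheaves of $Li^*i_*\Fc_y$ are sums of copies of $\Fc_y$. Hence $(y,T_vy')\in W$ implies that $\sExt^j_{X_b}(\Fc_y,\Fc_{y'})\otimes\xi_v$ has nonzero cohomology for some $j$. By Lemma \ref{L:homogeneous}, the fibers of
\[ \tf_b\times W_b\to X_b\times X_b,\qquad (v,y,y')\mapsto(y,T_vy') \]
have dimension at most $c$. It follows that $\dim W_b\le n+c$ and $\dim W\le2n$. If $z\ne0$ and $W$ misses $\Xc^\circ\times_S\Xc^\circ$, the image of this map lies in a set of dimension less than $2n$, and then $\dim W<2n$.

Thus $\Kc$ has length $2n$ and is exact outside codimension $2n$. By the acyclicity lemma it is a Cohen--Macaulay sheaf placed in degree $2n$, whose support has pure dimension $2n+1$. No component of the support lies over $z=0$, and every $W$ with $z\neq0$ has dimension $2n$. So a general point $(y,y')$ of such a $W$ lies in $\Xc^\circ\times_S\Xc^\circ$.

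At that point $\Ext^{2n}(\Fc_y,\Fc_{y'})\neq0$, so $\Hom(\Fc_{y'},\Fc_y)\ne0$ by Serre duality. Both sheaves are numerically trivial line bundles on an integral variety. They are therefore isomorphic, and $y=y'$ by Lemma \ref{L:translations}(2).

So $\Kc$ is supported on the diagonal. Over the smooth fibers it is a line bundle on the diagonal \cite{Mu}. Being Cohen--Macaulay, it is one everywhere.
\end{proof}

\section{Some facts about transforms of line bundles}\label{S:transforms}
For a local line bundle $M$ of degree $k>0$, put
\[ E(M):=\pr_{2*}(\Pc\otimes\pr_1^*M). \]
This sheaf is reflexive, because $\Pc$ is reflexive and $\pr_2$ is equidimensional. On a smooth fiber it is a simple vector bundle of rank $k^n$ with $c_1/\rk=-\Theta/k$ \cite{Mu}. In particular, its endomorphisms are functions on the base. By \eqref{E:biext} and Lemma \ref{L:translations}(1),
\begin{equation}\label{E:semihom}
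T_v^*E(M)\simeq E(M\otimes\xi_v)\simeq E(M)\otimes\xi_{-v/k}.
\end{equation}

\begin{lem}\label{L:flatness}\
\begin{enumerate}
\item If $E(L\otimes H^m)$ is locally free at $y$ for infinitely many $m>0$, then $\Pc$ is flat over the second factor at all points above $y$.
\item For a single fibration with integral fibers, $\Pc$ is flat above the complement of a closed analytic subset of codimension at least two in $B$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By GAGA we may work on a projective scheme over $\Oc_y$. On the open set where a given section of $H$ is nonzero, the sections of $\Pc\otimes\pr_1^*L$ form the direct limit of the modules $E(L\otimes H^m)_y$. A cofinal set of these modules is free.

(2) The set of $y$ above which flatness fails is closed, analytic and invariant under translations. A reflexive sheaf is locally free outside codimension three, so by (1) this set has codimension at least three. By Lemma \ref{L:translations}(3), an invariant irreducible set whose image has codimension $c$ has itself codimension at most $2c$. Hence $c\geq2$.
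\end{proof}

We now globalize $E(M)$. Let $\lambda\in H^2(\Xc,\Zb)$ have degree $k>0$. Trivializing its image in $H^2(\Xc,\Oc)$ over each $U_i$ gives line bundles $M_i$ of class $\lambda$, with $M_i\simeq M_j\otimes\xi_{v_{ij}}$. Up to sign, the cocycle $v=v(\lambda)$ is the image of $\lambda$ under \eqref{E:leray}. On $\Xc^s$ the $M_i$ form an $\alpha_{v+ks}$-twisted line bundle $M$. For $s=-(v+u)/k$ we therefore obtain an $\alpha_s$-twisted sheaf on $\Xc^u$,
\[ E^u(\lambda):=\pr_{2*}(\Pc^{s,u}\otimes\pr_1^*M). \]
Put $\Ac(\lambda):=\sEnd E^0(\lambda)$. This is a reflexive algebra of rank $k^{2n}$ on $\Xc$, Azumaya outside codimension three. Its Brauer class is $\exp(\pm2\pi i\lambda/k)$.

For a coherent sheaf $\Ac$ of rank $k^{2n}$ on a hyperk\"ahler manifold $X$, define the \textbf{defect}
\begin{equation}\label{E:defect}
\delta(\Ac):=(k^{2n-2}-k^{2n})\td_2(X)-\ch_2(\Ac)\in H^4(X,\Qb).
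\end{equation}
For the rest of this section, $X$ is a single fibration with integral fibers.

\begin{lem}\label{L:continuity} If $\gamma$ is locally trivial, then $\delta(\Ac(\lambda))=0$ if and only if $\delta(\Ac(\lambda+\gamma))=0$.
\end{lem}
\begin{proof}
We may take $u:=v(\gamma)$ with values in $R^1\pi_*\Zb$, so that $X^u=X$. The twisted sheaves $E^u(\lambda)$ and $E^0(\lambda+\gamma)$ have the same local pieces and the same twisting line bundles. By simplicity their gluing maps differ by units on the base, so their endomorphism algebras agree. Hence the flat family $(X^{tu},\sEnd E^{tu}(\lambda))$, $t\in\Cb$, joins $(X,\Ac(\lambda))$ to $(X,\Ac(\lambda+\gamma))$. The defect is locally constant along it.
\end{proof}

\begin{prop}[\textbf{Two Chern numbers}]\label{P:chern} Let $h$ be an integral class of positive degree, and let $\lambda=mh+\theta+\gamma$ with $\gamma$ locally trivial. For all large $m$, independently of $\gamma$, the defect $\delta=\delta(\Ac(\lambda))$ satisfies
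\begin{enumerate}
\item $\sigma^*\delta=0$;
\item $\int_X\delta\,\eta^{n-1}f^{n-1}=0$ for all $\eta\in H^2(X,\Qb)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $k=\deg\lambda$ and $s=-v(\lambda)/k$. Then $M$ is an ordinary line bundle on $\check X:=X^s$, relatively ample by Lemma \ref{L:translations}(4). Since $\check X$ is a deformation of $X$, it has the same Riemann--Roch formula. Let $E_r:=\Phi^{s,0}(M^r)$. Taking $m$ large, Serre vanishing gives $E_1=E^0(\lambda)$. The bound on $m$ does not depend on $\gamma$, since we may use the same $M_i$ for all $\gamma$.

(1) By base change, $\sigma^*\Ac(\lambda)=\sEnd(\pi_*M)$. The vector bundle $\pi_*M$ has Hilbert polynomial
\[ j\longmapsto R\big(q(\lambda)+2jk\,q(\theta,f)\big). \]
The same construction for the class $\theta$ gives a line bundle on $B$, by relative Kodaira vanishing. So $R(q(\theta)+2jq(\theta,f))$ is a translate of the polynomial $\binom{j+n}{n}$. The Hilbert polynomial of $\pi_*M$ is therefore $\binom{kj+c+n}{n}$ for some $c\in\Qb$.

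Let $x$ be the hyperplane class and write $\td(B)=P(x)$. Riemann--Roch on $B$ now gives $\ch(\pi_*M)=k^ne^{cx/k}P(x/k)/P(x)$. Hence
\[ \sigma^*\ch\Ac(\lambda)=k^{2n}\,\frac{P(x/k)P(-x/k)}{P(x)P(-x)}. \]
The normal bundle of the section is $\Omega^1_B$, so $P(x)P(-x)=\sigma^*\td(X)$. The terms of degree two give (1).

(2) Let $\Gamma\subset B$ be a general line, with smooth preimages $Y\subset X$ and $\check Y\subset\check X$. By Lemma \ref{L:flatness}(2) and Proposition \ref{P:flat}, the natural map $R\pi_*M^{r-1}\to R\pi_*R\sHom(E_1,E_r)$ is an isomorphism near $\Gamma$. So
\begin{equation}\label{E:euler}
\chi\big(Y,R\sHom(E_1,E_r)\big)=\chi(\check Y,M^{r-1}).
\end{equation}
We will compare the two sides to lowest order in $r-1$.

For $r=1$ and for large $r$, the restriction of $E_r$ to $Y$ is a twisted vector bundle. Let $\kappa(r)=1+\kappa_2(r)+\kappa_3(r)+\cdots$ be the characteristic class $e^{-c_1/\rk}\ch/\rk$ of its projectivization. We claim that
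\begin{equation}\label{E:bott}
\kappa(1)^\vee\kappa(r)\td(Y)=\td(Y)+\kappa_2(1)+\kappa_2(r),
\end{equation}
and that $\kappa_2(r)$ is represented by a form supported near the singular fibers.

This is Bott's vanishing argument. Differentiating \eqref{E:semihom}, we see that the field of each local section $v$ of $\tf|_\Gamma$ lifts to $\Pb(E_r)$. The lift is unique by simplicity, so the lifts commute and are $\Oc_\Gamma$-linear in $v$. By Lemma \ref{L:translations}(3), over a disc around each critical value there are $n-1$ such fields which are independent at every point. Use a partition of unity on $\Gamma$ to choose a smooth connection on $\Pb(E_r)$ with the following properties. It is compatible with the holomorphic structure, it agrees with the lifts of those $n-1$ fields over the discs, and it agrees with the lifts of all the fields outside smaller discs.

The curvature vanishes on pairs of vectors in the span of $T^{0,1}Y$ and the fields in question. Over the discs it thus lies in an ideal generated by two $1$-forms. Outside the smaller discs it lies in an ideal generated by one. Over the discs, Lie derivatives give a connection on $TY$ with curvature in the same ideal. So the forms $\kappa_j$, $j\ge2$, vanish outside the smaller discs, and all characteristic forms of degree at least three vanish over the discs. This proves the claim.

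By the claim and Lemma \ref{L:translations}(4), the number $\int_Y\kappa_2(1)\eta^{n-1}$ depends only on $\deg\eta$. So it equals $(\deg\eta)^{n-1}\beta$, where $\beta:=\int_Y\kappa_2(1)\theta^{n-1}$.

Next, $\int_Ye^{\epsilon\eta}\td(Y)=\int_Xe^{\epsilon\eta}(1-e^{-f})^{n-1}\td(X)$. This is an $(n-1)$-st finite difference, in $j$, of $R(\epsilon^2q(\eta)+2j\epsilon q(\eta,f))$. Consequently
\begin{equation}\label{E:lowest}
\int_Ye^{\epsilon\eta}\td(Y)=\frac{(\epsilon\deg\eta)^{n-1}}{(n-1)!}\,\tau+O(\epsilon^n),\qquad \tau:=\int_Y\td_2(X)\theta^{n-1}.
\end{equation}
In particular $\int_Y\td_2(X)\eta^{n-1}=(\deg\eta)^{n-1}\tau$. Formula \eqref{E:lowest} also holds on $\check Y$, with the same $\tau$.

The Chern character of $R\sHom(E_1,E_r)$ is a polynomial in $r$. Its rank is $k^{2n}r^n$. Its $c_1/\rk$ is $(r-1)\eta_r$, where $\eta_r\in H^2(X,\Qb)$ is a Laurent polynomial in $r$ with $\deg\eta_r=1/(kr)$. Its restriction to $Y$ is $k^{2n}r^ne^{(r-1)\eta_r}\kappa(1)^\vee\kappa(r)$. So $\kappa(r)$ is a Laurent polynomial too, and \eqref{E:bott} holds identically in $r$. By \eqref{E:bott} and \eqref{E:lowest}, the coefficients of $(r-1)^{n-1}$ in \eqref{E:euler} give
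\[ k^{2n}k^{-(n-1)}(\tau+2\beta)=k^{n-1}\tau. \]
Thus $2k^{2n}\beta=(k^{2n-2}-k^{2n})\tau$. Since $\ch_2\Ac(\lambda)|_Y=2k^{2n}\kappa_2(1)$, this proves (2).
\end{proof}

\section{Wild Brauer classes}\label{S:wild}
In this section and the next, $X$ is any projective hyperk\"ahler manifold, viewed as an algebraic variety. The following example shows the behavior we are looking for.

\begin{example}\textbf{Noncommutative tori.} Let $\zeta$ be a primitive $p$-th root of unity. Consider the $\Zb_p[\zeta]$-algebra with invertible generators $x_1,y_1,\dots,x_n,y_n$, where $x_iy_i=\zeta y_ix_i$ and all other pairs commute. Its center is generated by the $x_i^{\pm p}$ and $y_i^{\pm p}$. After inverting $p$ it is an Azumaya algebra of rank $p^{2n}$ on a torus. Modulo $\zeta-1$ it is commutative, and consists of all $p$-th roots of functions on that torus.
\end{example}

Spread $X$ out to a smooth projective scheme over a smooth $\Zb$-algebra contained in $\Cb$. We arrange that $\omega$ stays nondegenerate, and that the Hodge cohomology groups are free and commute with base change. If $X$ has a fibration with a section and integral fibers, we spread these out too, keeping the fibers geometrically integral of dimension $n$.

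For every large prime $p$, the base ring embeds in the ring of integers $O_K$ of a finite extension $K$ of $\Qb_p$. The embedding extends to an isomorphism $\Cb\simeq\overline\Qb_p$, which we fix. We get a smooth model $\Xf$ over $O_K$, with special fiber $\bar X$, such that $H^0(\bar X,\Omega^1)=0$ and $H^0(\bar X,\Omega^2)$ is spanned by $\omega$. We enlarge $K$ whenever convenient.

Let $F$ be the completion of the function field of $\Xf$ along $\bar X$. Its residue field $\bar F$ is the function field of $\bar X$.

\begin{defn} A class in $\Br(X)[p]$ is \textbf{tame} if, for $K$ large enough, it is split by an unramified extension of $F$. Otherwise it is \textbf{wild}.
\end{defn}
The tame classes form a subgroup. Results of the following kind are proved in \cite{BN,FKW,ANP}; we include the short argument that suffices here.

\begin{lem}\label{L:wild} For all large $p$ there are wild classes.
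\end{lem}
\begin{proof}
Suppose not. Henselization and completion have the same Galois cohomology. So there is an affine \'etale $V\to\Xf$, with nonempty special fiber, such that $H^2(X,\Fb_p)$ restricts to zero on the geometric generic fiber of $V$. Let $X_C$ and $V_C$ be the rigid generic fibers of the formal completions over $C=\Cb_p$. By the primitive comparison theorem \cite[Theorem 5.1]{Sc}, the map $H^2(X,\Fb_p)\otimes O_C/p\to H^2(X_C,\Oc^+/p)$ has cokernel killed by the maximal ideal of $O_C$. Hence $g:=\zeta-1$ kills the image of
\begin{equation}\label{E:almost}
H^2(X_C,\Oc^+/p)\longrightarrow H^2(V_C,\Oc^+/p).
\end{equation}

Let $\nu$ be the projection from the pro-\'etale site of $X_C$ to the \'etale site of the formal model. By \cite[\S6 and Theorem 8.3]{BMS}, the complex $\widetilde\Omega=L\eta_gR\nu_*\widehat\Oc^+$ has cohomology sheaves
\[ \Omega^i\simeq R^i\nu_*\widehat\Oc^+/(g\text{-torsion}), \]
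and it maps to $R\nu_*\widehat\Oc^+$ by multiplication by $g^i$ in degree $i$. Its hypercohomology spectral sequence degenerates after inverting $p$, by a count of dimensions. It therefore degenerates, since the Hodge groups are torsion free. So $\omega$ lifts to $H^2(\widetilde\Omega)$, and gives a class $w\in H^2(X_C,\widehat\Oc^+)$ whose image in $H^0(\Omega^2)$ is $g^2\omega$.

By \eqref{E:almost}, the class $gw$ is divisible by $p$ on $V_C$. Then $g^3\omega$ is divisible by $p$ on the completion of $V$. This is false for $p\geq5$, as $g^{p-1}$ is a unit times $p$.
\end{proof}

We will use three properties of Kato's refined Swan conductor; see \cite[\S\S5--7]{K} and \cite[\S2]{BN}.
\begin{enumerate}
\item[(a)] The group $\Br(F)[p]$ has an exhaustive increasing filtration $\fil_m$, $m\geq0$, and classes in $\fil_0$ are split by unramified extensions. For $m\geq1$ there is a homomorphism $\rsw_m:\fil_m\to\Omega^2_{\bar F}\oplus\Omega^1_{\bar F}$ with kernel $\fil_{m-1}$.
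\item[(b)] If $\alpha\in\fil_m$ comes from $\Br(\Xf_K)$, then both components of $\rsw_m\alpha$ are regular on $\bar X$.
\item[(c)] Let $F'/F$ be finite with ramification index $e$, and suppose $\rsw_m\alpha=(\psi,0)$. Then $\alpha_{F'}\in\fil_{em}$, and $\rsw_{em}\alpha_{F'}$ is a unit times the image of $(\psi,0)$.
\end{enumerate}

\begin{lem}\label{L:division} Let $D$ be a central simple $F$-algebra of dimension $p^{2n}$ representing a wild class $\alpha\in\Br(\Xf_K)[p]$. Then $D$ is a division algebra. If $O_D$ is its valuation ring and $\varpi$ is a uniformizer of $K$, then $O_D/\varpi\simeq\bar F^{1/p}$.
\end{lem}
\begin{proof}
By (a) and (b), $\rsw_m\alpha$ is a nonzero multiple of $(\omega,0)$ for some $m\geq1$. Let $F'$ be a finite splitting field, with residue field $\bar F'$. By (c), $\omega$ maps to zero in $\Omega^2_{\bar F'}$. Since $\omega$ is nondegenerate, the map $\Omega^1_{\bar F}\otimes\bar F'\to\Omega^1_{\bar F'}$ has rank at most $n$. Both spaces have dimension $2n$, so $\dim\Omega^1_{\bar F'/\bar F}\geq n$. This means that
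\[ [\bar F':\bar F\cdot(\bar F')^p]\geq p^n. \]
So $\alpha$ has index at least $p^n$, and $D$ is a division algebra.

Apply the inequality to a maximal subfield $F'$ of $D$, which has degree $p^n$. We find that $F'$ has the same value group as $F$, and that $(\bar F')^p\subset\bar F$. Every element of $D$ lies in a maximal subfield. Hence $O_D/\varpi$ is a division algebra of dimension $p^{2n}$ over $\bar F$, in which every $p$-th power lies in $\bar F$. It is commutative by the Noether--Jacobson theorem. It thus embeds in $\bar F^{1/p}$, which has the same dimension.
\end{proof}

\section{Azumaya algebras and the Frobenius morphism}\label{S:frobenius}
We need a standard Lefschetz type lemma, which will be used twice.

\begin{lem}\label{L:lefschetz} Let $A$ and $A/\varpi$ be regular local rings, with $\varpi\ne0$, and let $M$ be a finitely generated reflexive $A$-module. Suppose that $M/\varpi$ embeds in a free $A/\varpi$-module, with quotient $Q$ supported in codimension at least three in $\operatorname{Spec}A/\varpi$. Then $Q=0$ and $M$ is free.
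\end{lem}
\begin{proof}
If $Q\neq0$, localize so that it has finite length. Then $H^1_\mf(M/\varpi)=Q$ and $H^2_\mf(M/\varpi)=0$. As $H^1_\mf(M)=0$, we get an exact sequence
\[ 0\to Q\to H^2_\mf(M)\xrightarrow{\ \varpi\ }H^2_\mf(M)\to0. \]
By local duality, $H^2_\mf(M)$ is dual to $\Ext^{\dim A-2}_A(M,A)$. This has finite length, because the localizations of $M$ at nonmaximal primes have projective dimension at most $\dim A-3$. By Nakayama's lemma $H^2_\mf(M)=0$, so $Q=0$. Thus $M/\varpi$ is free, and so is $M$.
\end{proof}

\begin{thm}[\textbf{Bogomolov inequality for wild classes}]\label{T:frobenius} Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$, with $p$ and $\bar X$ as in Section \ref{S:wild}. Let $\Ac$ be a reflexive $\Oc_X$-algebra of rank $p^{2n}$, Azumaya in codimension one, whose generic fiber represents a wild class. Then:
\begin{enumerate}
\item In $\ell$-adic cohomology, $\delta(\Ac)$ specializes to the class of an effective cycle $Z$ of codimension two on $\bar X$. In particular $\int_X\delta(\Ac)h^{2n-2}\geq0$ for $h$ ample.
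\item If $Z=0$, or equivalently if $\int_X\delta(\Ac)h^{2n-2}=0$, then $\Ac$ is an Azumaya algebra.
\end{enumerate}
Here $h$ is any class which stays ample on $\bar X$, as a given ample class does for a suitable model and all large $p$.
\end{thm}
\begin{proof}
Take $K$ so large that $\Ac$ and its Brauer class are defined over $K$, and put $D=\Ac\otimes F$. Let $\tilde\Ac$ be the sheaf on $\Xf$ of sections of $\Ac$ which lie in $O_D$. It is a reflexive coherent algebra, flat over $O_K$.

By Lemma \ref{L:division}, $\tilde\Ac/\varpi$ is a subalgebra of $\bar F^{1/p}$ of full rank. It is finite over $\Oc_{\bar X}$, so it lies in the integral closure $\Oc_{\bar X}^{1/p}$. We obtain
\[ 0\to\tilde\Ac/\varpi\to\Oc_{\bar X}^{1/p}\to Q\to0. \]
The middle term is the pushforward of $\Oc_{\bar X}$ under Frobenius. It is locally free because $\bar X$ is smooth. Grothendieck--Riemann--Roch for Frobenius reads
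\[ \ch(\Oc_{\bar X}^{1/p})\td(\bar X)=\sum_ip^{2n-i}\td_i(\bar X). \]
As $\td_1=0$, this sheaf has $\ch_1=0$ and $\ch_2=(p^{2n-2}-p^{2n})\td_2$.

The trace form makes $\Ac$ self-dual, so $\ch_1(\Ac)=0$. Hence $Q$ is supported in codimension at least two, and its cycle $Z$ in that codimension has class $\ch_2(Q)=\delta(\Ac)$. This proves (1).

If $Z=0$, Lemma \ref{L:lefschetz} shows that $\tilde\Ac$ is locally free along $\bar X$. It is then locally free everywhere, since $\Xf$ is proper. The locus where $\Ac\otimes\Ac^{op}\to\sEnd\Ac$ fails to be invertible is now a divisor, and so it is empty.
\end{proof}
Since $\ch_2(\Ac)=-c_2(\Ac)$ and $\td_2(X)=c_2(X)/12$, part (1) is the inequality stated in the introduction.

\section{Holomorphic T-duality}\label{S:duality}
\begin{thm}[\textbf{T-duality across singular fibers}]\label{T:main} Let $\pi:X\to B=\Pb^n$ be a principally polarized Lagrangian fibration with a section on a hyperk\"ahler manifold. Suppose that the fibers of $\pi$ are integral, or more generally that $\pi$ has arbitrarily small deformations with integral fibers. Then the Poincar\'e bundle of the smooth fibers extends to a coherent sheaf on $X\times_BX$ which is flat over both factors. For all $s,u\in H^1(B,\Omega^1_B)$ this sheaf induces an equivalence
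\[ \Phi^{s,u}:D^b(X^s,\alpha_{-u})\xrightarrow{\ \sim\ }D^b(X^u,\alpha_s). \]
\end{thm}
\begin{proof}
By Lemma \ref{L:family} in the appendix, $X=X_0$ for a good family $\Xc$. We will show that its Poincar\'e sheaf is flat.

\medskip\noindent\underline{Step 1}\ \ \emph{Choices.} There are countably many classes $\lambda$, and each $\Ac(\lambda)$ is locally free outside codimension three in $\Xc$. Choose $z\neq0$ so that all these singular sets meet $X':=X_z$ in codimension at least three.

Recall that $h$ is an ample class on $X$, and put $d=\deg h$. Let $p=md+1$ be a prime, large enough for Proposition \ref{P:chern} to apply to $X'$ and for Section \ref{S:wild} to apply to both $X$ and $X'$. By Dirichlet's theorem there are infinitely many such primes.

For large $p$ we have $\Br(X)[p]=H^2(X,\Zb)/(pH^2(X,\Zb)+\Pic X)$, and the locally trivial classes in $(\Pic X)^\perp$ map onto this group. By Lemma \ref{L:wild} we can therefore choose $\gamma$, locally trivial on $\Xc$, such that
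\[ \lambda:=mh+\theta+\gamma \]
gives a wild class on $X$. Note that $\deg\lambda=p$. In the same way, choose $\gamma'$ locally trivial on $X'$ such that $\lambda+\gamma'$ gives a wild class on $X'$.

On a projective manifold our sheaves of algebras are algebraic by GAGA. Their algebraic Brauer classes are the stated ones, as one sees by tensoring $E^0$ with a vector bundle of the opposite twist and applying GAGA again.

\medskip\noindent\underline{Step 2}\ \ \emph{The defect vanishes on $X'$.} Write $\Ac'(\cdot)$ for the algebras of Section \ref{S:transforms} formed on the single fibration $X'$. Theorem \ref{T:frobenius}, applied to $\Ac'(\lambda+\gamma')$, gives an effective cycle $Z$ on the reduction of $X'$.

By Proposition \ref{P:chern}(2) with $\eta$ ample, each component of $Z$ has image of dimension at most $n-2$ in the base. The components have dimension $2n-2$, and the fibers are integral of dimension $n$. So $Z=\pi^*Z_B$ for an effective cycle $Z_B$. By Proposition \ref{P:chern}(1), the class $[Z_B]=\sigma^*[Z]$ is zero. Thus $Z=0$. Lemma \ref{L:continuity} now gives $\delta(\Ac'(\lambda))=0$.

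\medskip\noindent\underline{Step 3}\ \ \emph{Local freeness along $X$.} The reflexive sheaf $\Ac:=\Ac(\lambda)$ on $\Xc$ is flat over $\Db$, and its restriction to each $X_z$ is torsion free. By base change, $\Ac|_{X'}$ agrees with $\Ac'(\lambda)$ on the smooth points of the fibers. So $\Ac'(\lambda)$ is its reflexive hull, and by the choice of $z$ the two differ only in codimension at least three. Chern characters are constant in flat families, so
\[ \delta(\Ac|_X)=\delta(\Ac|_{X'})=0. \]

The sheaf $\Ac|_X$ is Azumaya in codimension one. Let $\Ac_0$ be its reflexive hull, and let $Z'$ be the codimension two cycle of $\Ac_0/(\Ac|_X)$. Then $\delta(\Ac_0)=-[Z']$. The class of $\Ac_0$ is wild, so Theorem \ref{T:frobenius} shows that $Z'=0$ and that $\Ac_0$ is locally free.

Now apply Lemma \ref{L:lefschetz}, with $\varpi$ the coordinate on $\Db$. It shows that $\Ac$ is locally free, hence Azumaya, at each point of $X\subset\Xc$. Near such a point $\Ac$ is a matrix algebra, so its reflexive module $E^0(\lambda)$ is a sum of reflexive sheaves of rank one. These are line bundles. Thus $E^0(\lambda)$ is locally free along $X$.

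\medskip\noindent\underline{Step 4}\ \ \emph{Conclusion.} Since $\gamma$ is locally trivial, $E^0(\lambda)$ is locally of the form $E(L\otimes H^m\otimes\xi_v)$. By \eqref{E:semihom}, the sheaf $E(L\otimes H^m)$ is locally free along $X$. This holds for infinitely many $m$.

By Lemma \ref{L:flatness}(1), $\Pc$ is flat over the second factor above $z=0$. It is then flat everywhere after shrinking $\Db$, and it is flat over the first factor by symmetry. Its restriction to $X\times_BX$ is the required sheaf, and Proposition \ref{P:flat} gives the equivalences.
\end{proof}

\noindent\underline{Some consequences of the duality}

\medskip\noindent(A)\quad For $s=u=0$ we get an autoequivalence of $D^b(X)$ which takes points to sheaves. So $X$ parametrizes a flat family of simple, mutually orthogonal sheaves on its own fibers, compactifying the dual torus fibration.

\medskip\noindent(B)\quad For $u=0$ the theorem reads $D^b(X^s)\simeq D^b(X,\alpha_s)$. This exchange of a torsor for a gerbe is the holomorphic form of the Pontryagin duality in \cite{D}. The manifold $X^s$ need not be algebraic, and $\alpha_s$ need not be torsion.

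\medskip\noindent(C)\quad For large $m$ the twisted bundle $E^0(\lambda)|_X$ is the transform of a line bundle. So the Azumaya algebra $\Ac|_X$ has the cohomology of $\Oc_X$, and the bundle is simple and rigid. Its defect is zero, so the inequality of Theorem \ref{T:frobenius} is sharp.

\section{Conclusion}
The first question left open is whether the hypothesis on deformations in Theorem \ref{T:main} is automatic. It is for the known principally polarized fibrations, as the appendix shows. We have also not proved that $\Pc$ is Cohen--Macaulay, as Arinkin's sheaf is.

A second direction concerns polarizations which are not principal, such as those on generalized Kummer varieties. There the dual is a different space, and may be an orbifold or a noncommutative resolution. Theorem \ref{T:frobenius} still applies, but one needs a candidate for the dual.

Finally, compactness entered through the fact that $\bar X$ has only one $2$-form, and through the Chern numbers. A local substitute for these two steps would bring Hitchin systems within reach of the method.

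\appendix
\section{Connection with the known hyperk\"ahler manifolds}
Here we construct good families and check the hypotheses of Theorem \ref{T:main} in examples. Let $\Def(X,f)$ be the smooth germ of deformations of $X$ on which $f$ remains a $(1,1)$-class. The fibration extends over it \cite{Ma3}. Let $N\subset\Def(X,f)$ be the closed analytic set where some fiber is not integral. The hypothesis of Theorem \ref{T:main} says that $N$ is a proper subset.

\begin{lem}\label{L:family} Under the hypotheses of Theorem \ref{T:main}, $X$ is the central member of a good family.
\end{lem}
\begin{proof}
The section is a Lagrangian $\Pb^n$. By \cite{V} it deforms over the smooth hypersurface $\Def(X,f,\sigma)\subset\Def(X,f)$ defined by $\sigma^*[\omega]=0$, and it remains a section there.

Twisting a fibration moves its period along the line $[\omega]+\Cb f$ \cite{Mk,AR}. This line is transverse to the hypersurface, because $\sigma^*f\neq0$. So the twists of members of $\Def(X,f,\sigma)$ fill a neighborhood of the origin. Twisting does not change the fibers, so $N$ cannot contain $\Def(X,f,\sigma)$. Take a disc in that hypersurface which meets $N$ at most at the origin.
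\end{proof}

\begin{cor}\label{C:known} Let $\pi:X\to\Pb^n$ be a Lagrangian fibration with a section. Suppose that $X$ is of type OG10, or that $X$ is of type $K3^{[n]}$ and $q(f,H^2(X,\Zb))=\Zb$. Then the conclusions of Theorem \ref{T:main} hold.
\end{cor}
\begin{proof}
For both types the Fujiki relation gives $\int_X\lambda^nf^n=n!\,q(\lambda,f)^n$. So $\pi$ is principally polarized exactly when $q(f,H^2(X,\Zb))=\Zb$. For OG10 this always holds, because $f$ is primitive and isotropic and the discriminant of $q$ is squarefree.

In each case the fibrations in question form one deformation class; see \cite{Mk,W} for $K3^{[n]}$ and \cite{MO} for OG10. Each class has a member with integral fibers. For $K3^{[n]}$, take the relative compactified Jacobian of the primitive polarization on a $K3$ surface of Picard rank one. For OG10, take the compactified intermediate Jacobian fibration of a general cubic fourfold \cite{LSV}.

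The germs $\Def(X,f)$ are smooth, and $N$ is analytic. So the condition that $N$ be a proper subset is open and closed in families, and it holds throughout the deformation class.
\end{proof}

\end{document}
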